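# Deterministic Edge-Connectivity Augmentation in $O(m\log^5 n)$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cen, Li and Panigrahi gave a Monte Carlo $\tilde O(m)$-time algorithm for edge-connectivity augmentation and splitting-off with polynomially bounded weights. We give a deterministic algorithm for both problems that takes $O(m\log^5 n)$ time for arbitrary integer weights. The same bound holds for extreme sets, minimum cut and the cactus of minimum cuts. The main tool is a deterministic method for selecting $O(\log^2 n)$ trees from an implicit tree packing. It uses neither flows nor expander decompositions.

## 1. Introduction

Let $G=(V,E,w)$ be an undirected graph with $n\ge2$ vertices and positive integer weights. Parallel input edges are merged, and $m=|E|+n$. The *value* $\delta(Y)$ of $Y\subseteq V$ is the weight of the edges with exactly one end in $Y$. The edge connectivity is denoted by $\lambda$. We consider three problems.

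- **Augmentation.** Given an integer $\tau\ge2$, add integer-weighted edges of least total weight so that every cut has value at least $\tau$. In the *degree-bounded* version, the weight added at each vertex $v$ may be at most a given integer $\beta(v)$, and infeasibility must be reported. (For $\tau=1$ one only has to connect the components.)
- **Splitting-off.** The input is a graph on $V\cup\{v_0\}$ in which $v_0$ has even weighted degree and every cut separating two vertices of $V$ has value at least $\tau\ge2$. Pair the units of weight at $v_0$ and replace each pair $uv_0,v_0v$ by $uv$, discarding loops, so that the graph on $V$ is $\tau$-edge-connected.
- **Extreme sets.** A nonempty $X\subsetneq V$ is *extreme* if $\delta(Y)>\delta(X)$ for all nonempty $Y\subsetneq X$. These sets form a laminar family. Compute its tree.

### Previous results

Nagamochi and Ibaraki [18] solved augmentation and splitting-off deterministically in $\tilde O(mn)$ time. Benczúr and Karger [5] gave a Monte Carlo $\tilde O(n^2)$ algorithm.

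The fastest known algorithm is the Monte Carlo $\tilde O(m)$ algorithm of Cen, Li and Panigrahi [9], which assumes polynomially bounded weights. Its exponent is not stated. Multiplying out its nested loops gives seven logarithmic factors: one each for scales, trees, centroid levels and dynamic trees, and three for sampled spiders.

For polynomially bounded weights, a deterministic $m^{1+o(1)}$ bound can be assembled from later work. One computes a Gomory–Hu tree by Abboud et al. [1], extracts the extreme sets [19], and applies the reduction of [8] with the cactus algorithm of He, Huang and Saranurak [12].

For minimum cut, Henzinger, Li, Rao and Wang [13] gave a deterministic $\tilde O(m)$ algorithm, which extends to the cactus [12]. Their polylogarithmic factor is unspecified, and large weights cost a further factor logarithmic in the total weight.

### New results

We count word operations and arithmetic operations, including integer division. All numbers have $O(\log(nW))$ bits, where $W$ is the largest input number. The operation counts do not depend on $W$, so the algorithms are strongly polynomial.

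**Theorem 1.** *Extreme sets, augmentation, degree-bounded augmentation and splitting-off can be solved deterministically in $O(m\log^5 n)$ time, for arbitrary integer weights.*

| Augmentation algorithm | Time | Guarantee | Weights |
|---|---|---|---|
| [18] | $\tilde O(mn)$ | deterministic | arbitrary |
| [9] | $\tilde O(m)$ | Monte Carlo | polynomial |
| [1] with [8, 12, 19] | $m^{1+o(1)}$ | deterministic | polynomial |
| **Theorem 1** | $O(m\log^5 n)$ | deterministic | arbitrary |

To our knowledge this is the first deterministic near-linear algorithm for these problems. It is also the first near-linear one, even with randomness, whose running time is independent of the weights.

We do not use [13]. We therefore also obtain a new deterministic near-linear minimum cut algorithm, with an explicit exponent.

**Theorem 2.** *For a connected graph, one can deterministically compute the following in $O(m\log^5n)$ time: a minimum cut, the cactus of all minimum cuts, and $O(\log^2n)$ spanning trees such that every cut of value at most $1.1\lambda$ has at most two edges in one of them.*

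### Method and credit

Following Chekuri and Quanrud [10], we represent a fractional tree packing as a single tree that changes $\tilde O(m)$ times while a clock runs from $0$ to $1$. Karger's method [15] would inspect this tree at random times.

To choose the times deterministically, it suffices to have a few vertex orders such that every relevant cut consists of $O(1)$ intervals in one of them. Our main step, Theorem 4, constructs these orders by recursion on vertex subsets. Shortcutting an Euler tour to a subset never increases its crossings with a cut, so no error accumulates in the recursion.

Several ingredients come from earlier work:

- Implicit packings are restricted to terminal sets in [1].
- Pessimistic estimators are due to Raghavan [20], and Li [16] applied them to minimum cut.
- The view of cuts as unions of rectangles appears in [17].
- Our first scale decomposition follows the windowing of [6].
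- Lemma 8 adapts [3, 4, 7].
- The fact that extreme sets are connectivity classes goes back to [19].
- Section 6 follows [5, 8, 11, 19]. We include proofs to show that this stage is deterministic and independent of the weights.

We have not optimized constants.

## 2. Preliminaries

All logarithms in running times refer to the original $n$. A set *separates* a pair, or an edge, if it contains exactly one of its two elements. It *splits* $X$ if it contains some but not all of $X$. We use submodularity and posimodularity:
$$\delta(X)+\delta(Y)\ge\delta(X\cap Y)+\delta(X\cup Y),\qquad \delta(X)+\delta(Y)\ge\delta(X\setminus Y)+\delta(Y\setminus X).$$

Call $X$ *$d$-strong* if, for every partition of $X$ into $k$ parts, the edges between different parts weigh at least $(k-1)d/2$.

**(E1)** Every nonempty $Y\subsetneq V$ contains an extreme set of value at most $\delta(Y)$. Take a minimal nonempty subset of value at most $\delta(Y)$.

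**(E2)** An extreme set $X$ is $\delta(X)$-strong, and $G[X]$ is connected. Indeed, for a partition into $k\ge2$ parts $X_i$, twice the weight between parts is $\sum_i\delta(X_i)-\delta(X)>(k-1)\delta(X)$.

**(E3)** Extreme sets are laminar. This follows from posimodularity.

**Clusters.** Given keys on the edges of a graph, its *clusters* are the singletons and the components of the subgraphs $\{\text{key}\ge\theta\}$, over all $\theta$. Kruskal's algorithm and lowest common ancestors give the tree of clusters and their values in $O(\log n)$ time per edge.

Suppose $Y\ne V$ is a cluster, and every extreme subset of $Y$ of value at most $\delta(Y)$ is a cluster. By (E1), $Y$ is extreme if and only if every cluster strictly inside $Y$ has larger value. We call this the *cluster test*. One bottom-up pass performs it for all clusters.

**Cited results.** Besides standard deterministic data structures, we use two results.

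**(R1)** A minimum spanning forest of a graph with $N$ edges can be maintained deterministically under edge deletions in $O(N\log^2N)$ total time [14].

**(R2)** Suppose we are given $\lambda>0$ and $t$ spanning trees such that every minimum cut has at most two edges in one of them. Then the cactus can be computed deterministically in $O(tm\log^2n)$ time [12, Section 3].

Here the cactus is a connected multigraph of size $O(n)$, together with a map from $V$ to its nodes. After doubling any bridges, each edge lies on exactly one cycle, and the minimum cuts of $G$ are the preimages of its two-edge cuts.

## 3. Choosing a few times deterministically

A *timed graph* $\Gamma$ is a multiset of *timed edges*. Each is an ordered pair of nodes together with a half-open subinterval of $[0,1)$, during which it is *alive*. The length of this interval is its *mass*. Let $\Gamma_x$ be the graph alive at time $x$.

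Write $c_\Gamma(S,x)$ for the number of edges of $\Gamma_x$ separated by $S$. Its mean
$$\bar c_\Gamma(S)=\int_0^1c_\Gamma(S,x)\,dx$$
is the total mass of the timed edges separated by $S$. For a linear order $\sigma$, let $\operatorname{alt}(S,\sigma)$ be the number of consecutive pairs separated by $S$.

Fix
$$K=1152,\qquad M=4K,\qquad r=C\lceil\log_2n\rceil^2,$$
where $C$ is a sufficiently large integer constant. All computed times are multiples of $1/L$, where $L=n^{O(1)}$ is a sufficiently large multiple of $8Mr$.

### 3.1 Good orders give good times

**Lemma 3.** *Let $h\in\{3,160M\}$. We are given at most $r$ pairs $(\sigma,\Gamma)$, each consisting of a linear order and a timed graph on the same nodes. Each $\Gamma$ has at most $N=n^{O(1)}$ nodes and timed edges, and at most $a$ edges alive at any time.*

*In $O(r(N+ra)\log n)$ time we can find times $x_1,\dots,x_r$ such that, for every given pair and every set $S$,*
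$$\operatorname{alt}(S,\sigma)\le K\ \text{ and }\ \bar c_\Gamma(S)\le0.9h\quad\Longrightarrow\quad c_\Gamma(S,x_j)<h\text{ for some }j.$$

**Proof.** *Blocks.* Fix a pair $(\sigma,\Gamma)$. For each dyadic interval of positions in $\sigma$, list the timed edges whose first end lies in that interval. Sort each list by the position of the second end. Every timed edge is in $O(\log n)$ lists.

If $\operatorname{alt}(S,\sigma)\le K$, then $S$ and its complement divide $\sigma$ into at most $K+1$ intervals. Each is a disjoint union of $O(\log n)$ dyadic intervals. Hence the timed edges separated by $S$ form a disjoint union of at most $R$ contiguous runs in the lists, for a fixed $R=O(\log n)$.

Put $\eta=1/(100R)$. Cut every list greedily into *blocks*, starting a new block whenever the next edge would bring the current mass above $\eta$. Each block has mass at most $\eta$ or is a single edge. Any two consecutive blocks have total mass above $\eta$.

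For a set $S$ satisfying both hypotheses, take the blocks that meet its runs. A run has at most two blocks that stick out of it, and each of these has mass at most $\eta$. So the blocks taken cover all timed edges separated by $S$, and their total mass is at most $0.9h+0.02$. Their number is at most $2(0.9h+0.02)/\eta+R=O(\log n)$.

*Choosing the times.* Let $\mathcal B$ be the collection of all blocks of all pairs. Let $n_B(x)$ be the number of edges of block $B$ alive at time $x$, and put
$$g_B(x)=\min\{n_B(x),h\}/h.$$
Divide $[0,1)$ into $r$ equal windows, and let $\bar g_{B,j}$ be the mean of $g_B$ on window $j$.

Start with $y_B=1$ for all $B$. For $j=1,\dots,r$ do the following.

1. Let $y'_B$ be $y_B/(1+\bar g_{B,j}/10)$, rounded up to a multiple of $1/r$. If no edge of $B$ is alive during window $j$, simply let $y'_B=y_B$.
2. Choose $x_j$ in window $j$ to minimize $\sum_By'_B\,g_B(x_j)$.
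3. Set $y_B=y'_B(1+g_B(x_j)/10)$.

A minimum is at most a mean, so each window increases $\sum_By_B$ by at most $1.1|\mathcal B|/r$. At the end, therefore, every $y_B$ is at most $3|\mathcal B|$.

We have $1.1^g\le1+g/10$ for $g\in[0,1]$, and $\sum_j\bar g_{B,j}\le r\operatorname{mass}(B)/h$. Thus
$$1.1^{\sum_jg_B(x_j)}\le3|\mathcal B|\prod_j\Big(1+\frac{\bar g_{B,j}}{10}\Big)\le3|\mathcal B|\exp\Big(\frac{r\operatorname{mass}(B)}{10h}\Big).$$
Taking logarithms gives
$$\frac1r\sum_j\min\{n_B(x_j),h\}\le1.05\operatorname{mass}(B)+\frac{11h\ln(3|\mathcal B|)}r.$$

Sum this over the $O(\log n)$ blocks taken for $S$. Since $|\mathcal B|=O(rN\log n)$, the last terms total at most $0.1$ when $C$ is large. The function $\min\{\cdot,h\}$ is subadditive, so
$$\frac1r\sum_j\min\{c_\Gamma(S,x_j),h\}\le1.05(0.9h+0.02)+0.1<h.$$
Hence some $j$ has $c_\Gamma(S,x_j)<h$.

*Running time.* For each pair, sort the edges once by second end and distribute them to the lists. This, and sorting all interval endpoints by time, takes $O(rN\log n)$ time.

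A window involves only the timed edges alive during it. Summed over windows, there are $O(N+ra)$ of these per pair, and each is in $O(\log n)$ blocks. With one counter per block, a first sweep of the window computes the means and a second finds the minimizer. ∎

### 3.2 Constructing good orders

**Theorem 4.** *Let $T$ be a timed graph with $N=n^{O(1)}$ timed edges on a set $U_0$ of at most $n+1$ nodes. Suppose every $T_x$ is a spanning tree.*

*In $O(N\log^4n+|U_0|\log^5n)$ time we can compute at most $r$ linear orders of $U_0$ such that every $S$ with $\bar c_T(S)\le4$ has $\operatorname{alt}(S,\sigma)\le K$ for one of these orders $\sigma$.*

**Proof.** Call $S$ *small* if $\bar c_T(S)\le4$. Call a list of orders of $U\subseteq U_0$ *good* if every small set has at most $K$ alternations in one of them.

*Shortcut tours.* Maintain an Euler tour of $T_x$ as a cyclic sequence with one token per node and two per edge. At each time of change, perform the deletions and then the insertions, keeping one tour per tree in between. Each update cuts and rejoins tours at $O(1)$ places.

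For $U\subseteq U_0$, let $C_U$ be the timed graph that joins each node of $U$ to the next node of $U$ on the current tour. An update changes the successors of $O(1)$ nodes of $U$. Balanced search trees that count the tokens of $U$ find these changes in $O(\log n)$ time. Thus $C_U$ has $O(N)$ timed edges and can be built in $O(N\log n)$ time.

The tour traverses each tree edge twice. Consequently
$$\bar c_{C_U}(S)\le8\qquad\text{for every small }S\text{ and every }U.\tag{1}$$

We construct a good list of at most $r$ orders of $U$ recursively, starting from $U=U_0$. The case $|U|=1$ is trivial, so let $|U|\ge2$.

*Removing a constant fraction of the nodes.* In $C_U$ every node has outgoing mass $1$, and there are no loops. A uniformly random $A\subseteq U$ sends expected mass $|U|/4$ to $U\setminus A$. By conditional expectations, we find in $O(N)$ time a set $A$ that sends at least this much.

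Let $I$ consist of the nodes of $A$ that send mass at least $1/8$ to $U\setminus A$. Then $|U|/4\le|I|+|U|/8$, so $|I|\ge|U|/8$. Put $U'=U\setminus I$, which is nonempty. Recursively compute a good list $\Sigma$ for $U'$.

For each $v\in I$, retain mass exactly $1/8$ from its timed edges into $U'$. Let $\mu_v(u)$ be eight times the retained mass from $v$ to $u$. Then $\mu_v$ is a probability distribution on $U'$, and the supports of these distributions have total size $O(N)$.

Given $S$, call $u$ *wrong for $v$* if $S$ separates $u$ and $v$. Let $p_v$ be the $\mu_v$-probability of a wrong node. By (1), every small $S$ satisfies
$$\sum_{v\in I}p_v\le64.\tag{2}$$

*Anchors and test edges.* For $v\in I$, divide $[0,1)$ into intervals of lengths $\mu_v(u)$, in an arbitrary fixed order. The *anchor* $a_v(x)$ is the node whose interval contains $x$. It does not depend on any order in $\Sigma$.

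For each $\sigma\in\Sigma$, lay out the same intervals again, now in the order $\sigma$. Let $q_{v,\sigma}(y)$ be the node whose interval contains $y$ in this second layout. Let $\psi_{v,\sigma}$ translate each interval of the first layout onto its copy in the second. This is a measure-preserving bijection of $[0,1)$.

The *test edges* of $v$ at time $x$ are the $M$ pairs
$$\Big(a_v(x),\ q_{v,\sigma}\big((\psi_{v,\sigma}(x)+i/M)\bmod1\big)\Big),\qquad 0\le i<M.$$
For fixed $i$, this pair is a step function of $x$ with $O(|\operatorname{supp}\mu_v|)$ steps. For uniform $x$, each of its two ends has distribution $\mu_v$.

Let $\Gamma_\sigma$ be the timed graph on $U'$ consisting of all these test edges and $M$ copies of $C_{U'}$. It has $O(N)$ timed edges, of which $M|U|$ are alive at any time.

Apply Lemma 3 to the pairs $(\sigma,\Gamma_\sigma)$ with $h=160M$. For each returned time $x$, output one order of $U$: cut open the cycle $(C_{U'})_x$, and insert every $v\in I$ immediately after $a_v(x)$.

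*The new list is good.* Let $S$ be small, and choose $\sigma\in\Sigma$ with $\operatorname{alt}(S,\sigma)\le K$. A test edge of $v$ is separated by $S$ only if one of its ends is wrong for $v$. This has probability at most $2p_v$. By (1) and (2),
$$\bar c_{\Gamma_\sigma}(S)\le8M+128M\le0.9h.$$
So at some returned time $x$ we have
$$Mc+t<160M,\tag{3}$$
where $c=c_{C_{U'}}(S,x)$ and $t$ is the number of test edges separated at time $x$.

By (2), at most $256$ nodes have $p_v>1/4$. Consider any other $v\in I$. In its $\sigma$-layout, the wrong nodes occupy at most $K$ intervals of total length at most $1/4$. These contain at most $M/4+K=M/2$ of any $M$ points spaced $1/M$ apart. So if $a_v(x)$ is wrong, at least $M/2$ test edges of $v$ are separated. In total, at most $256+2t/M$ anchors are wrong.

Inserting $v$ after an anchor that is not wrong creates no alternation. Any other insertion creates at most two. By (3), the order output for $x$ has at most
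$$c+512+4t/M\le512+\tfrac4M(Mc+t)\le1152=K$$
alternations.

*Running time.* One level takes $O(r(N+r|U|)\log n)$ time. There are $O(\log n)$ levels, and their sizes $|U|$ decrease geometrically. The total is $O(rN\log^2n+r^2|U_0|\log n)$. ∎

## 4. Packing forests

In this section $H$ is a connected weighted multigraph with at most $n$ nodes and $m_H$ edges, where $1\le m_H=O(m)$. The parameter $d>0$ is rational.

**Lemma 5.** *In $O(m_H\log^3n)$ time we can compute a partition $\mathcal P$ of the nodes of $H$ and a timed graph $T$ with $O(m_H\log n)$ timed edges. Each $T_x$ is a spanning tree on the nodes of $H$ and one new node $o$, and $F_x=T_x-o$ is a forest in $H$. Moreover:*

1. *Each edge $e$ belongs to $F_x$ for total time at most $2.4\,w(e)/d+1/(100m_H)$.*
2. *For every $x$, each part of $\mathcal P$ lies in one tree of $F_x$.*
3. *Every $d$-strong set lies in one part of $\mathcal P$.*

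**Proof.** Since $\ln1.1>1/12$, we can choose $J=\Theta(\log n)$ with $(J+1)n\,e^{J/12}<1.1^J$.

Replace each edge $e$ by $J$ copies, of levels $1,\dots,J$. Give each copy the budget $2.4\,w(e)/(dJ)$, rounded up to a multiple of $1/L$. Join $o$ to every node by an edge of level $J+1$ with unlimited budget.

Let $T_x$ be the minimum spanning tree of the surviving edges with respect to levels, using a fixed tie-breaking rule. A copy spends its budget at unit rate while it is in the tree, and is deleted when the budget is exhausted. A copy that enters the tree stays until it is deleted. So (R1) and a priority queue of deletion times give the claimed time and size.

The trees of $F_x$ are the components of the surviving copies. Let $\mathcal P$ be these components just before time $1$. Statement 2 follows. Statement 1 holds because we may take $L\ge100Jm_H$.

For statement 3, let $X$ be $d$-strong and let $0\le t<1$. For $0\le j\le J$, consider the graph on $X$ formed by the surviving copies of level at most $j$ with both ends in $X$. Let $k_j(t)+1$ be its number of components at time $t$. We make two observations.

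- At most $k_i(t)$ edges of $T_t$ inside $X$ have level above $i$. Otherwise some of them would form a cycle together with surviving copies of level at most $i$. The heaviest edge of this cycle would be in $T_t$, which is impossible.
- For $j\ge1$, the edges of $H[X]$ between the $k_j(t)+1$ components weigh at least $k_j(t)d/2$. Their level-$j$ copies are exhausted. So the level-$j$ copies inside $X$ have spent at least $1.2\,k_j(t)/J$.

Comparing the amounts spent above level $i$ gives
$$\frac{1.2}J\sum_{j>i}k_j(t)\le\int_0^tk_i(x)\,dx.$$
Multiply by $1.1^i$, sum over $0\le i\le J$, and put $\Psi=\sum_j1.1^jk_j$. Using $\sum_{i<j}1.1^i=10(1.1^j-1)$ and $k_j\le n$, we obtain
$$\Psi(t)\le(J+1)n+\frac J{12}\int_0^t\Psi(x)\,dx.$$
By Grönwall's inequality, $\Psi(t)\le(J+1)n\,e^{J/12}<1.1^J$. Hence $k_J(t)=0$ for all $t<1$. ∎

**Theorem 6.** *In $O(m_H\log^5n)$ time we can select $r$ of the forests $F_x$ of Lemma 5 with the following property. Every subset $Y$ of a part of $\mathcal P$ with $\delta_H(Y)\le1.1d$ separates at most two edges of some selected forest.*

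**Proof.** By Lemma 5, $\bar c_F(Y)\le2.64+0.01<2.7$. The set $Y$ lies in one tree of $F_x$, and exactly one edge of $T_x$ joins that tree to $o$. So $\bar c_T(Y)\le4$.

Apply Theorem 4 to $T$. Delete $o$ from the resulting orders, which creates no alternations. Then apply Lemma 3 with $h=3$ to the pairs $(\sigma,F)$, one for each order $\sigma$. ∎

## 5. Extreme sets

### 5.1 Scales

For $Q\ge3$, a *$Q$-labeling* assigns a number $s(g)>0$ to each edge $g$ of $G$ so that:

**(L1)** $s(g)<\delta(Y)$ whenever $Y$ separates $g$.

**(L2)** $Qs(g)\ge\delta(X)$ whenever $g$ lies inside an extreme set $X$.

The *closure* of a labeling replaces $s(uv)$ by the maximum, over all $u$–$v$ paths, of the least label on the path. It can be computed from a maximum spanning forest in $O(m\log n)$ time. It preserves (L1), because a set separating $u$ and $v$ separates an edge of every such path. It also preserves (L2). We always work with closed labelings.

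Given a closed $Q$-labeling, cover $\bigcup_g(s(g),Qs(g)]$ by disjoint *scales* $(d,D]$ with $D=1.1d$. Each time, choose $D$ to be the largest point not yet covered.

At scale $(d,D]$, contract the edges with $s(g)\ge D$ and delete those with $Qs(g)\le d$. The remaining edges are *active*. Each resulting component with at least one edge is an *instance*.

An edge is active exactly when $(s(g),Qs(g)]$ meets the scale. Hence all instances together have $O(m\log Q)$ edges.

The nodes of an instance $H$ are vertex sets of $G$. We identify a set of nodes with its union, and $\delta$ continues to mean value in $G$. Thus $\delta_H\le\delta$.

By closedness, every edge of $G$ inside a node is contracted, and every edge of $G$ between two nodes of $H$ belongs to $H$. Processing the scales downwards with union–find therefore builds all instances, and the values of their nodes, in $O(m\log Q\log n)$ time. By (L1),
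$$\text{every set that splits a node has value greater than }D.\tag{4}$$

**Lemma 7.** *Let $g$ lie inside an extreme set $X$, with $s(g)<\delta(X)$. Then $\delta(X)$ lies in a scale $(d,D]$ at which $g$ is active, and $X$ is a $d$-strong set of nodes in the instance containing $g$.*

**Proof.** By (L2), $\delta(X)\in(s(g),Qs(g)]$. This gives the scale and shows that $g$ is active. By (4), $X$ splits no node. By (L2), no edge inside $X$ is deleted. Now apply (E2). ∎

### 5.2 First pass: a 3-labeling

The closure of $w/2$ is a $4m$-labeling. Indeed, (L1) is clear. By (E2), each extreme set $X$ is connected by edges of weight at least $\delta(X)/(2m)$, which gives (L2).

Run Lemma 5 on every instance of this labeling. The instances have $O(m\log n)$ edges in total, so this takes $O(m\log^4n)$ time. Afterwards, whenever an edge $g$ lies inside a part at scale $(d,D]$, raise its label to $D/3$ if it is smaller.

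Property (L1) is preserved. Let $Y$ separate such an edge $g$. If $Y$ splits a node, use (4). Otherwise $Y$ induces a cut of the instance that contains an edge of every $F_x$. Lemma 5 then gives $1\le2.4\,\delta(Y)/d+0.01$, so $\delta(Y)\ge0.375D>D/3$.

Property (L2) now holds with $Q=3$. An edge inside an extreme set $X$ either already had label at least $\delta(X)$, or now has label at least $D/3\ge\delta(X)/3$, by Lemmas 7 and 5.

Take the closure. From now on $s$ is this closed $3$-labeling, and its instances have $O(m)$ edges in total.

### 5.3 Processing one forest

**Lemma 8.** *Let $H$ be an instance, $\mathcal P$ a partition of its nodes, and $F$ a forest on its nodes such that each part lies in one tree of $F$. In $O(m_H\log^3n)$ time we can compute, for every edge $g$ of $H$ inside a part $P$, a number $\kappa_F(g)$ such that:*

1. *$\kappa_F(g)=\delta(Y)$ for some $Y\subseteq P$ that separates $g$.*
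2. *$\kappa_F(g)\le\delta(Y)$ for every $Y\subseteq P$ that separates $g$ and at most two edges of $F$.*

**Proof.** For each part $P$, take the minimal subtree of $F$ containing $P$ and suppress its degree-two nodes outside $P$. The resulting tree $T_P$ has size $O(|P|)$. Preorder sorting and lowest common ancestors build all these trees in $O(m_H\log n)$ time.

Fix $P$ and root $T_P$. Attach one dummy edge leading to a new leaf outside $P$. For an edge $e$ of $T_P$, let $A_e$ be the set of nodes of $P$ below $e$. For distinct edges $e,f$ and $Z\in\{\emptyset,P\}$, put
$$Y_Z(e,f)=A_e\,\triangle\,A_f\,\triangle\,Z.$$
A set as in statement 2 separates one or two of the non-dummy edges of $T_P$. So it has this form, with $f$ the dummy edge if it separates only one.

For each $Z$, form the complete graph whose vertices are the edges of $T_P$, and give the pair $ef$ the cost $\delta(Y_Z(e,f))$. Compute a minimum spanning tree of this graph, and list the sets corresponding to its pairs. Define $\kappa_F(g)$ as the least value of a listed set separating $g$.

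The set $Y_Z(e,f)$ separates $g$ if and only if exactly one of $e,f$ lies on the path in $T_P$ between the ends of $g$. If so, some consecutive pair on the path from $e$ to $f$ in the minimum spanning tree has the same property. That pair costs no more than $ef$. This proves statement 2. Taking $e$ on the path and $f$ the dummy edge shows that some listed set separates $g$, which gives statement 1.

It remains to implement the computation. For $Y\subseteq P$,
$$\delta(Y)=w(Y,P\setminus Y)+\sum_{v\in Y}b(v),\qquad\text{where } b(v)=\delta(v)-w(v,P\setminus\{v\}).$$
Create one *item* for each edge of $H[P]$, with its weight, the path $\Pi$ between its ends in $T_P$, and the bit $\epsilon=0$. Create one item for each $v\in P$, with weight $b(v)$, the path $\Pi$ from the root to $v$, and the bit $\epsilon=[Z=P]$. The cost of $ef$ is the total weight of the items for which $\epsilon+[e\in\Pi]+[f\in\Pi]$ is odd. Let $m_P$ be the number of items.

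Use Borůvka's algorithm. In each of its $O(\log n)$ rounds, the edges of $T_P$ are coloured by their current components. For every $e$ we need the cheapest $f$ of another colour.

Sweep $e$ through an order in which each heavy path of $T_P$ is consecutive, maintaining the costs of all $f$. For each item, $[e\in\Pi]$ changes $O(\log n)$ times. Each change adds one number to all costs and another along $\Pi$.

A top tree [2] performs these updates and queries in $O(\log n)$ time. Each of its nodes stores its cheapest edge and its cheapest edge of a different colour from that one. It does so separately for the edges on and off its boundary path, and additions along that path are lazy. A round thus takes $O(m_P\log^2n)$ time.

Finally, each listed set is a union of $O(1)$ preorder intervals. Regard the edges of $H[P]$ as points in the plane. Those separated by a listed set are then the points in $O(1)$ rectangles. Process the listed sets by increasing value, reporting and deleting points in a range tree. This assigns all $\kappa_F(g)$ in $O(m_P\log^2n)$ time. ∎

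### 5.4 Second pass

For each instance, at its scale $(d,D]$, apply Theorem 6. Then apply Lemma 8 to each selected forest. Give each edge inside a part the key $\kappa(g)=\min_F\kappa_F(g)$, and ignore the edges between parts. Over all instances this takes $O(m\log^5n)$ time.

For an edge $g$ inside a part $P$, these two results give
$$\kappa(g)\le\delta(Y)\quad\text{whenever }Y\subseteq P\text{ separates }g\text{ and }\delta(Y)\le D.\tag{5}$$

**Lemma 9.** *Every extreme set $X\subseteq P$ with $\delta(X)\le D$ is a cluster for $\kappa$.*

**Proof.** By (4), $X$ is a set of nodes, and by (E2) it is connected in the instance. Assume it has at least two nodes. Among the sets of nodes $Y\subseteq P$ that split $X$, choose one of least value, and put $\varphi=\delta(Y)$.

By Lemma 8(1), every edge inside $X$ has key at least $\varphi$. It suffices to show that $\kappa(uv)<\varphi$ for each edge with $u\in X$ and $v\in P\setminus X$.

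If $\delta(X)<\varphi$, apply (5) to $X$. Otherwise $\varphi\le D$. Since $X$ is extreme, both $\delta(X\setminus Y)$ and $\delta(X\cap Y)$ exceed $\delta(X)$. Posimodularity and submodularity give
$$\delta(Y\setminus X)<\varphi,\qquad\delta(Y\cup X)<\varphi.$$
The first set separates $uv$ if $v\in Y$, and the second does if $v\notin Y$. Apply (5). ∎

By Lemma 9, the cluster test correctly identifies the extreme sets among the clusters of value at most $D$, other than $V$. Say that these sets are *found* in the instance.

For each edge $g$ of $G$, consider the sets found in instances containing $g$ that contain both ends of $g$. Let $\operatorname{key}(g)$ be the maximum of their values and $s(g)$. These keys are computed by lowest common ancestors in the cluster trees.

Let $X$ be any extreme set of $G$.

- If $g$ lies inside $X$, then $\operatorname{key}(g)\ge\delta(X)$. Either $s(g)\ge\delta(X)$, or Lemmas 7, 5 and 9 show that $X$ is found in an instance containing $g$.
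- If $X$ separates $g$, then $\operatorname{key}(g)<\delta(X)$. We have $s(g)<\delta(X)$ by (L1). By (E3), an extreme set containing both ends of $g$ strictly contains $X$, so it has smaller value.

Since $G[X]$ is connected, $X$ is a cluster for these keys. One last cluster test yields the tree of extreme sets. The total time is $O(m\log^5n)$, which proves the first part of Theorem 1.

The numbers stay short. In each of the two passes, a scale endpoint is a label times $Q(10/11)^j$ with $j=O(\log(nW))$. The times and potentials of Section 3 have $O(\log n)$ bits.

**Proof of Theorem 2.** By (E1), an extreme set of least value is a minimum cut. Apply Theorem 6 with $H=G$ and $d=\lambda$. The set $V$ is $\lambda$-strong, so there is one part and the selected forests are spanning trees. Now (R2) gives the cactus in a further $O(m\log^4n)$ time. ∎

## 6. Augmentation and splitting-off

Call $z:V\to\mathbb Z_{\ge0}$ a *budget* for $G$ if $z(V)$ is even and
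$$\delta(Y)+z(Y)\ge\tau\qquad\text{for all nonempty }Y\subsetneq V.\tag{6}$$
By (E1), it suffices to check (6) on extreme sets.

**Proposition 10.** *Given $\tau\ge2$ and a budget $z$, we can find in $O(m\log^5n)$ time a set of $O(n)$ integer-weighted edges that makes $G$ $\tau$-edge-connected and adds weight at most $z(v)$ at each vertex $v$.*

### 6.1 Chains

Suppose the current connectivity is $\theta\le\tau-2$. Call a maximal extreme set *live* if its value is at most $\tau-2$.

Every extreme set of value $\theta$ is maximal, and each side of a minimum cut contains one. So the live sets can be listed as $X_1,\dots,X_p$ with $p\ge2$ and $\delta(X_1)=\delta(X_p)=\theta$. We call $X_1$ and $X_p$ the *ends*.

A *chain* [5] consists of one unit edge between $X_i$ and $X_{i+1}$ for each $i<p$. By (6), $z(X_i)\ge2$, so the endpoints can be chosen within the budget. A *round* adds a chain and subtracts its degrees from $z$.

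**Lemma 11.** *A round creates no new extreme set, raises the connectivity to $\theta+1$, and leaves a budget for the new graph.*

**Proof.** Let $\gamma$ be the cut function of the chain, and put $\delta'=\delta+\gamma$. Suppose $S$ is extreme for $\delta'$ but not for $\delta$.

By (E1), some $\delta$-extreme $Y\subsetneq S$ has $\delta(Y)\le\delta(S)$. We have $\delta'(Y)>\delta'(S)$, and $Y$ lies in one maximal extreme set. Hence
$$\gamma(S)<\gamma(Y)\le2.\tag{7}$$
The function $\gamma$ is monotone on the subsets of any one $X_i$. So $S$ is contained in no $X_i$.

Suppose $S$ splits $X_i$. Then $\delta'(S\setminus X_i)>\delta'(S)$, and posimodularity gives $\delta'(X_i\setminus S)\le\delta'(X_i)-1$. On the other hand, $\delta(X_i\setminus S)\ge\delta(X_i)+1$. Therefore $\gamma(X_i\setminus S)\le\gamma(X_i)-2$. So $X_i$ is not an end, and both chain endpoints in $X_i$ belong to $S$.

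It follows that, for every $i$, the chain endpoints in $X_i$ are either all in $S$ or all outside $S$. Call $i$ *in* or *out* accordingly. By (7), some index is in, and the status changes at most once along the chain. So an end is in, say $X_1$.

Ends are not split, so $X_1\subsetneq S$ and $\delta'(S)<\delta'(X_1)=\theta+1$. This forces $\delta(S)=\theta$ and $\gamma(S)=0$, so every index is in. But $V\setminus S$ also has value $\theta$, and so contains some $X_i$. This is a contradiction.

Thus the new connectivity is attained on an old extreme set. Those of value $\theta$ gain at least one, and $X_1$ gains exactly one. The new connectivity is therefore $\theta+1$.

No chain edge lies inside an old extreme set, so $\delta+z$ is unchanged on these sets. Finally, $z(V)$ stays even. ∎

### 6.2 Simulating the rounds

We perform rounds until the connectivity is at least $\tau-1$. By Lemma 11, all extreme sets that ever occur belong to the original tree. By (E1), a member of that tree is currently extreme if and only if all its proper descendants currently have larger value.

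Store the current values on this tree. Heavy paths and segment trees support path additions and subtree minimum queries in $O(\log^2n)$ time. Keep the vertices with $z\ge1$, and those with $z\ge2$, in search trees ordered by leaf position.

A live set $X$ receives $\rho$ chain endpoints per round, where $\rho=1$ for an end and $\rho=2$ otherwise. Divide its rounds into *phases* as follows.

- If some $v\in X$ has $z(v)\ge\rho$, let $\xi$ be the least current value of a descendant of $X$ that avoids $v$, or $\infty$ if there is none. It is found by temporarily adding a large number to all sets containing $v$. Place all $\rho$ endpoints at $v$ for the next
$$\min\left\{\left\lfloor\frac{z(v)}\rho\right\rfloor,\ \left\lceil\frac{\min\{\xi,\tau-1\}-\delta(X)}\rho\right\rceil\right\}\ge1$$
rounds.
- Otherwise $\rho=2$, and $X$ has two vertices with $z=1$. Use them for one round.

In the first case, descendants containing $v$ gain exactly as much as $X$, and the others gain nothing. So $X$ is live at the start of every round of the phase. The effect of a whole phase is at most two path additions.

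When a phase ends, either $X$ has permanently ceased to be live, or some $z(v)$ has just dropped to $1$ or $0$. Hence there are $O(n)$ phases.

If $X$ has ceased to be extreme, descend from $X$ to find its maximal currently extreme subsets, and continue with the live ones. Each tree node is reached by at most one such descent. If $X$ was an end, its value equals the current connectivity. By (E1), one of these subsets has the same value, and it becomes an end.

Live sets are disjoint and evolve independently. We can therefore compute all phases, with their first and last rounds, in $O(n\log^2n)$ time.

Now sweep through the starts and finishes of the phases in order. Keep the current phases in a linked list, with those of the ends first and last. Each start or finish changes $O(1)$ chain edges. Output each edge with weight equal to the number of rounds for which it persisted. This gives $O(n)$ weighted edges.

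### 6.3 The last unit of connectivity

If the connectivity is at least $\tau$, we are done. Otherwise it is $\tau-1\ge1$, and the current graph has $O(m)$ edges. Compute its cactus by Theorem 2.

Follow an Euler tour of the cactus, listing the vertices mapped to each node at the first visit to that node. The tour crosses each two-edge cut exactly twice. So each side of each minimum cut is an arc of the resulting cyclic order of $V$.

Replace each vertex $v$ by $z(v)$ consecutive tokens, where $z$ is the remaining budget. The number of tokens is even. Join each token to the diametrically opposite one, and discard loops. The resulting edges form $O(n)$ weighted edges, found by one scan of the prefix sums of $z$.

By (6), both sides of every minimum cut contain a token. One side contains at most half of the tokens. Since it is an arc, the opposites of its tokens all lie on the other side. So every minimum cut gains an edge, and the connectivity reaches $\tau$. This proves Proposition 10. ∎

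### 6.4 Completing the proof of Theorem 1

**Augmentation.** Put $\beta=\infty$ if there are no degree bounds. Start with $z=0$ and visit the extreme sets bottom-up. Whenever $\delta(X)+z(X)<\tau$, increase $z$ inside $X$, subject to $z\le\beta$, until equality holds. If this is impossible, then $\delta(X)+\beta(X)<\tau$ and the instance is infeasible. With a search tree of unsaturated vertices, this takes $O(n\log n)$ time.

The maximal sets $Y_1,\dots,Y_k$ at which an increase occurred are disjoint. They contain the support of $z$, and they satisfy $z(Y_i)=\tau-\delta(Y_i)$. Any feasible augmentation must add weight at least $z(Y_i)$ across each $Y_i$. Its total weight is therefore at least $\lceil z(V)/2\rceil$.

If $z(V)$ is odd, add one unit at a vertex with $z(v)<\beta(v)$. If there is no such vertex, then $\beta(V)=z(V)<2\lceil z(V)/2\rceil$, and the instance is infeasible. In all remaining cases $z$ is now a budget. Proposition 10 returns an augmentation that respects $\beta$ and meets the lower bound.

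**Splitting-off.** Delete $v_0$ and put $z(v)=w(v_0v)$. The hypotheses say that $z$ is a budget. Apply Proposition 10, and realize each new edge $uv$ by splitting off the same weight from $uv_0$ and $v_0v$. The unused weight at $v_0$ is even. Pair it arbitrarily, which cannot decrease any cut of the graph on $V$. ∎
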